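\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\mC}{\mathbb C}
\newcommand{\mE}{\mathbb E}
\newcommand{\mF}{\mathbb F}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\rk}{\textnormal{rk}}
\newcommand{\res}[1]{\langle #1\rangle}

\title{On the Burgess bound for polynomials of high rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\chi$ be a non-trivial multiplicative character modulo a prime $p$ and let $F\in\mF_p[x_1,\ldots,x_n]$ have degree $d\ge2$. If the Birch rank of $F$ exceeds a constant depending only on $d$, we obtain a power saving in the sum of $\chi(F(x))$ over any box of side $p^{1/(4d)+\kappa}$, for every $\kappa>0$ and uniformly in the coefficients. This covers all non-singular forms in $2^{O(d)}$ or more variables. Earlier methods need sides longer than $p^{1/d}$ or $p^{1/4}$. A smaller exponent than $1/(4d)$ would improve Burgess's exponent $1/4$ for intervals. For arbitrary functions with Fourier coefficients $O(\sqrt p)$ we obtain the exponent $1/(2d)$, which is sharp.
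\end{abstract}

\maketitle

\section{Introduction}

In \cite{Bur}, Burgess showed that a non-trivial character $\chi$ modulo a prime $p$ cancels on every interval of length $p^{1/4+\kappa}$. Beginning with Davenport and Lewis \cite{DL}, many authors have studied the corresponding problem in several variables: given a polynomial $F$, how small can a box $\cB\subset\mZ^n$ be while
\[
\mE_{x\in\cB}\,\chi(F(x))=\frac1{|\cB|}\sum_{x\in\cB}\chi(F(x))
\]
is still provably small? Here a box is a product of $n$ intervals of integers, and $\chi(0)=0$.

Sides of length $p^{1/4+\kappa}$ were reached by Chang \cite{Cha} for binary quadratic forms, by Bourgain and Chang \cite{BC} for products of independent linear forms over $\mF_p$, and by Chu \cite{Chu1} for such products over $\bar\mF_p$. For general forms, Pierce and Xu \cite{PX} obtained the exponent $\frac12-\frac1{2(n+1)}$ and asked for $\frac14$. More recently, Chu \cite{Chu2} reached sides $p^{1/(d-1)+\kappa}$ for a class of polynomials of degree $d$ in many variables, which passes $\frac14$ when $d\ge6$. In a related direction, Schmidt \cite{Sch} counted solutions of congruences in boxes of side $p^{1/d+\kappa}$, when the rank is large in terms of $d$ and $\kappa$.

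Below the exponent $1/d$ the values of $F$ may fill only a tiny part of $\mF_p$. A polynomial with bounded coefficients maps $[1,H]^n$ into an interval of length $O(H^d)$, so the exponent that matches Burgess's theorem is $1/(4d)$. We reach this exponent for all polynomials of high rank in the sense of Birch \cite{Bir}.

\begin{definition}
Let $F$ be a polynomial of degree $d$ in $n$ variables over a field, with top degree part $F_d$. Its \emph{Birch rank} $\rk_B(F)$ is the codimension in $\mathbb A^n$, over the algebraic closure, of the variety $\nabla F_d=0$. We set
\[
\rho_0=\rho_0(d)=d^5\,2^{9d+50}.
\]
\end{definition}

If $p>d$ and $F_d$ is non-singular, then $\rk_B(F)=n$.

\begin{theorem}[Burgess bound in high rank]\label{main}
For $d\ge2$ and $\kappa>0$ there is $\delta=\delta(d,\kappa)>0$ with the following property. Let $\chi$ be a non-trivial character modulo a prime $p$, and let $F\in\mF_p[x_1,\ldots,x_n]$ have degree $d$ and $\rk_B(F)\ge\rho_0(d)$. If all sides of the box $\cB$ are at least $p^{1/(4d)+\kappa}$, then
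\[
|\mE_{x\in\cB}\,\chi(F(x))|\ll_{n,d,\kappa}p^{-\delta}.
\]
\end{theorem}

The exponent is below $\frac14$ in every degree, starting with $\frac18$ for quadratic polynomials, and the required rank does not depend on $\kappa$. We have not optimized $\rho_0$. We say nothing about forms of small rank, so the question of Pierce and Xu is answered here only in high rank.

The same proof gives an analogue of the P\'olya--Vinogradov inequality. Write $e(t)=e^{2\pi it}$ and $\hat w(a)=\sum_{y\in\mF_p}w(y)e(ay/p)$.

\begin{theorem}[P\'olya--Vinogradov bound in high rank]\label{main-pv}
Let $w:\mF_p\to\mC$ satisfy $|w|\le1$ and $|\hat w|\le C\sqrt p$, and let $F$ be as in theorem \ref{main}. If all sides of $\cB$ are at least $p^{1/(2d)+\kappa}$, then
\[
|\mE_{x\in\cB}\,w(F(x))|\ll_{n,d,\kappa,C}p^{-\delta}
\]
for some $\delta=\delta(d,\kappa)>0$.
\end{theorem}

Behind both results is a statement about arbitrary bounded functions. Let $[H]=\{1,\ldots,H\}$.

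\begin{theorem}[Transference]\label{transfer}
Let $0<\theta,\sigma<1$. Suppose $w:\mF_p\to\mC$ satisfies $|w|\le1$ and
\[
\Big|\sum_{t=1}^Nw(y+\gamma t)\Big|\le Np^{-\sigma}\qquad(y\in\mF_p,\ \gamma\in\mF_p^\times,\ N\ge p^\theta).
\]
Let $F$ have degree $d\ge2$ and $\rk_B(F)\ge112\,d2^d\sigma^{-2}$. Then for $p^{(\theta+\sigma)/d}\le H\le p$,
\[
|\mE_{x\in[H]^n}w(F(x))|\ll_{n,d,\sigma}p^{-\sigma/2}.
\]
\end{theorem}

Since the coefficients of $F$ are arbitrary residues, there is no given set of major arcs. We show that all significant frequencies of $F$ become major after one common dilation of $\mF_p$, and this gives theorem \ref{transfer}. To make the rank independent of $\kappa$ we use a dichotomy. If the values of $F$ are spread over many progressions of length $H^d$, then a mean value theorem of Shao \cite{Sha} gives a saving independent of $\kappa$. Otherwise $F$ has small integer coefficients up to an affine change of its values, and the major arcs can be summed with almost no loss.

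Section 2 contains applications and the optimality of the exponents. Section 3 passes to multilinear forms and proves theorem \ref{transfer}. Section 4 describes the polynomials whose values concentrate on a progression, and section 5 proves theorems \ref{main} and \ref{main-pv}.

\subsection{Notation}
We write $\|t\|$ for the distance from $t\in\mR$ to $\mZ$, and $\res y=p\|y/p\|$ for $y\in\mF_p$. For vectors, $|\cdot|$, $\|\cdot\|$ and $\res\cdot$ denote the maximum over the coordinates. Cubes such as $[-L,L]^n$ consist of integer points, and $e_1,\ldots,e_n$ is the standard basis. For functions on $\mF_p$ we put $(f,g)=\sum_yf(y)g(y)$, and the norms $\|f\|_s$ use counting measure. Implied constants may depend on $n$, $d$ and fixed parameters such as $\kappa,\eta,\epsilon$, but never on $p$, $H$ or $F$. We may therefore assume throughout that $p$ is large in terms of these parameters.

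\section{Applications}

\subsection{Power residues and primitive roots}

\begin{corollary}
Let $F$ and $\cB$ be as in theorem \ref{main}. There is $\delta'=\delta'(d,\kappa)>0$ such that:
\begin{enumerate}
\item For $k\mid p-1$, the equation $y^k=F(x)$ has $|\cB|(1+O(kp^{-\delta'}))$ solutions $(x,y)\in\cB\times\mF_p$.
\item The proportion of $x\in\cB$ for which $F(x)$ is a primitive root is $\frac{\varphi(p-1)}{p-1}+O(p^{-\delta'})$.
\end{enumerate}
\end{corollary}

\begin{proof}
The number of $k$-th roots of $z\in\mF_p$ is $1+\sum\chi(z)$, summed over the non-trivial $\chi$ with $\chi^k=1$. This gives (1). On $\mF_p^\times$ the indicator of the primitive roots is $\sum_\chi c_\chi\chi$, where $c_1=\frac{\varphi(p-1)}{p-1}$ and $\sum|c_\chi|\le2^{\omega(p-1)}\ll p^\epsilon$. By the Schwartz--Zippel lemma, $F$ vanishes on a proportion $O(p^{-1/(4d)})$ of $\cB$. This gives (2).
\end{proof}

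\subsection{Modular inverses}
For $h\ne0$ in $\mF_p$, let $w(y)=e(hy^{-1}/p)$ and $w(0)=0$. Weil's bound for Kloosterman sums gives $|\hat w|\le2\sqrt p$. Theorem \ref{main-pv} and the Erd\H os--Tur\'an inequality now yield the following.

\begin{corollary}
Let $F$ and $\cB$ be as in theorem \ref{main-pv}. The points $F(x)^{-1}/p\in\mR/\mZ$, for $x\in\cB$ with $F(x)\neq0$, have discrepancy $O(p^{-\delta'})$ for some $\delta'(d,\kappa)>0$.
\end{corollary}

\subsection{Optimality of the exponents}
Let $G=x_1^d+\ldots+x_n^d$, which has Birch rank $n$. Suppose that $|\mE_{x\in[H]^n}\chi(y+G(x))|\le\epsilon$ for every $y\in\mF_p$. Shifting an interval by $G(x)$ and averaging over $x$ gives
\[
\Big|\sum_{t=1}^N\chi(y+t)\Big|\le\epsilon N+2nH^d.
\]
So theorem \ref{main} with an exponent $\beta<1/(4d)$, for even one pair $(n,d)$ with $n\ge\rho_0(d)$, would replace Burgess's $1/4$ by $d\beta$.

For theorem \ref{main-pv}, let $w$ be the indicator of $[1,\sqrt p\,]$. Then $|\hat w|\le\sqrt p$, while $w(G(x))=1$ on all of $[H]^n$ if $nH^d\le\sqrt p$. Hence $1/(2d)$ cannot be lowered.

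\section{Reduction to multilinear forms and transference}

Given $F$ and $H$, let $\mu$ be the distribution of $F(x)$ for uniform $x\in[H]^n$. Thus
\[
\mE_{x\in[H]^n}w(F(x))=(\mu,w),\qquad\hat\mu(a)=\mE_{x\in[H]^n}e(aF(x)/p).
\]
We call $a\in\mF_p$ \emph{significant} if $|\hat\mu(a)|\ge1/p$.

\begin{proposition}[Common dilation]\label{dilation}
Let $0<\eta<1$, $\rk_B(F)\ge7d2^d\eta^{-2}$ and $p^{\eta/d}\le H\le p$. There is $\gamma\in\mF_p^\times$ such that every significant $a$ satisfies
\[
\|qa\gamma/p\|\le\frac{p^\eta}{2H^d}\qquad\text{for some integer }1\le q\le p^\eta.
\]
\end{proposition}

We first deduce theorem \ref{transfer}, using operators that will be needed again in section 5. Fix a smooth even function $\psi:\mR\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Its Fourier transform $\phi$ is an even Schwartz function. For $\gamma\in\mF_p^\times$, real $N\ge2$ and $1\le q<p$, put
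\begin{align*}
A_{\gamma,N}w(y)&=\frac1N\sum_{t\in\mZ}\phi\Big(\frac tN\Big)w(y+\gamma t),\\
P_{q,N}w(y)&=\frac1{qN}\sum_{t\in\mZ}c_q(t)\,\phi\Big(\frac t{qN}\Big)w(y+\gamma t),
\end{align*}
where $c_q$ is the Ramanujan sum. The $\gamma$ in $P_{q,N}$ will be clear from context. Both operators are symmetric with respect to $(\cdot,\cdot)$. Writing $\alpha=a\gamma/p$, Poisson summation shows that they multiply $\hat w(a)$ by
\begin{equation}\label{mult}
\psi(N\|\alpha\|)\qquad\text{and}\qquad\sum_{b\in\mZ,\ (b,q)=1}\psi(N(q\alpha-b))
\end{equation}
respectively. The M\"obius inversion formula for $c_q$ gives
\begin{equation}\label{mobius}
P_{q,N}=\sum_{m\mid q}\varepsilon_{q,m}A_{m\gamma,\,qN/m},\qquad\varepsilon_{q,m}\in\{0,\pm1\}.
\end{equation}

\begin{lemma}\label{decomp}
Let $1\le Q<p$ and $N>2Q$. Suppose every significant $a$ satisfies $\|qa\gamma/p\|\le1/(2N)$ for some $1\le q\le Q$. Then for $|w|\le1$,
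\[
(\mu,w)=\sum_{q\le Q}(\mu,P_{q,N}w)+O(p^{-1/2}).
\]
\end{lemma}

\begin{proof}
Since $N>2Q$, the intervals $|q\alpha-b|\le1/N$ around the reduced fractions $b/q$ with $q\le Q$ are disjoint. So the multiplier $M(a)$ of $\sum_qP_{q,N}$ lies in $[0,1]$. If $a$ is significant then $|q\alpha-b|\le1/(2N)$ for some $q\le Q$ and $b\in\mZ$. This remains true after cancelling common factors, so $M(a)=1$. By Parseval and Cauchy--Schwarz, the error is at most
\[
\frac1p\sum_a|\hat\mu(a)|(1-M(a))|\hat w(-a)|\le\frac1{p^2}\sum_a|\hat w(a)|\le p^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem \ref{transfer} assuming proposition \ref{dilation}]
Take $\eta=\sigma/4$, and apply lemma \ref{decomp} with $Q=p^\eta$ and $N=H^dp^{-\eta}$. By \eqref{mobius}, up to $O(p^{-1/2})$ the average is a signed sum of at most $p^{2\eta}$ terms $(\mu,A_{\gamma',N'}w)$ with $N'\ge p^\theta$. An interval of length at most $N'$ is a difference of two intervals with lengths between $p^\theta$ and $3N'$. Hence the sum of $w(y+\gamma't)$ over it is $O(N'p^{-\sigma})$. Partial summation on blocks of length $\lfloor N'\rfloor$ gives $|A_{\gamma',N'}w|\ll p^{-\sigma}$, and the theorem follows.
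\end{proof}

To prove proposition \ref{dilation} we pass to multilinear forms. For a polynomial $f$ of degree at most $d$, let $\Delta_hf(x)=f(x+h)-f(x)$ and
\[
\Phi_f(h_1,\ldots,h_{d-1})=\big(\Delta_{h_1}\cdots\Delta_{h_{d-1}}\Delta_{e_i}f\big)_{1\le i\le n}.
\]
This map is multilinear and depends only on the degree $d$ part of $f$. We use the following standard form of Weyl's inequality.

\begin{lemma}[{\cite[Lemmas 2.1--2.4]{Bir}}]\label{weyl}
Let $f\in\mR[x_1,\ldots,x_n]$ have degree at most $d$, and let $1\le L\le H$. Then
\[
|\mE_{x\in[H]^n}e(f(x))|^{2^{d-1}}\ll_{n,d}\frac{(\log2H)^n}{L^{n(d-1)}}\,
\#\Big\{h\in[-L,L]^{n(d-1)}:\|\Phi_f(h)\|\le\frac{L^{d-1}}{H^d}\Big\}.
\]
\end{lemma}

The case $L=H$ is Weyl differencing, which removes the lower order terms. The general case follows by applying Davenport's shrinking lemma in each variable. Both steps are uniform in the coefficients.

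\begin{lemma}\label{zeros}
Let $\ell>d$ be prime, and let $F$ be a polynomial of degree $d$ over $\mF_\ell$ with $\rk_B(F)\ge\rho$. For $1\le L<\ell/2$,
\[
\#\{h\in[-L,L]^{n(d-1)}:\Phi_F(h)=0\}\ll_{n,d}L^{n(d-1)-\rho}.
\]
\end{lemma}

\begin{proof}
The variety $Z=(\Phi_F=0)$ is a cone, and $\Phi_F(x,\ldots,x)=(d-1)!\,\nabla F_d(x)$. The diagonal has codimension $n(d-2)$, so $\dim Z\le n(d-1)-\rho$. A variety defined by boundedly many equations of bounded degree has $O(|S|^{\dim Z})$ points with all coordinates in a finite set $S$. This is the usual consequence of B\'ezout's theorem, obtained by fixing one coordinate at a time.
\end{proof}

Next we need common solutions for several frequencies. Over finite fields this is Lovett's positive correlation inequality \cite{Lov}. The proof for boxes subtracts solutions one variable at a time, as in the scaling lemma of Lampert and Ziegler \cite[\S4.2]{LZ}.

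\begin{lemma}\label{common}
Let $\Phi_1,\ldots,\Phi_k:(\mZ^n)^m\to\mR^n/\mZ^n$ be multilinear, and let $L$ be a positive integer. Suppose $\|\Phi_j(h)\|\le\tau$ has $N_j$ solutions in $[-L,L]^{nm}$. Then the system $\|\Phi_j(h)\|\le2^m\tau$, $1\le j\le k$, has at least
\[
N_1\cdots N_k\,(4L+1)^{-nm(k-1)}
\]
solutions in $[-2L,2L]^{nm}$.
\end{lemma}

\begin{proof}
For $0\le s\le m$, let $T_s$ be the set of tuples $(h^{(1)},\ldots,h^{(k)})$ with $\|\Phi_j(h^{(j)})\|\le2^s\tau$ for all $j$, such that $h^{(1)}_i=\ldots=h_i^{(k)}\in[-2L,2L]^n$ for $i\le s$ and $h_i^{(j)}\in[-L,L]^n$ for $i>s$. Then $|T_0|=N_1\cdots N_k$, and we must bound $|T_m|$.

Fix all variables except $x_j=h^{(j)}_{s+1}$, $1\le j\le k$. Sort the corresponding elements of $T_s$ by the differences $(x_j-x_1)_{j\ge2}$. There are at most $(4L+1)^{n(k-1)}$ classes. In a largest class, subtract one tuple $(x_j)$ from all the tuples. By linearity this produces distinct elements of $T_{s+1}$. Summing over the fixed variables gives $|T_{s+1}|\ge(4L+1)^{-n(k-1)}|T_s|$.
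\end{proof}

\begin{proof}[Proof of proposition \ref{dilation}]
Put $\rho=\rk_B(F)$ and
\[
k=\lceil3/\eta\rceil\le4/\eta,\qquad L=\lceil p^{\eta/(3d)}\rceil\le H,\qquad\tau=(2L)^{d-1}H^{-d}.
\]
We claim that for any significant $a_1,\ldots,a_k$ there is $\gamma\ne0$ with
\begin{equation}\label{helly}
\|a_i\gamma/p\|\le\tau\qquad\text{for all }i.
\end{equation}
By lemmas \ref{weyl} and \ref{common}, the number of $h\in[-2L,2L]^{n(d-1)}$ with $\|a_i\Phi_F(h)/p\|\le\tau$ for all $i$ is
\[
\gg L^{n(d-1)}p^{-2^{d-1}k}(\log p)^{-nk}.
\]
We have $p^{2^{d-1}k}\le p^{2\cdot2^d/\eta}$ and $L^\rho\ge p^{(7/3)2^d/\eta}$. So by lemma \ref{zeros}, one of these $h$ has $\Phi_F(h)\ne0$. Any non-zero coordinate $\gamma$ of $\Phi_F(h)$ satisfies \eqref{helly}.

It remains to choose a few frequencies which control all the others. Put $T=\lceil4^kp^{1/k}\rceil$ and $t=T\tau$, and consider the Bohr sets
\[
B(a_1,\ldots,a_j)=\{y\in\mF_p:\|a_iy/p\|\le t\text{ for all }i\}.
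\]
Starting from the empty list, append a significant frequency whenever this reduces the size of the Bohr set by a factor greater than $p^{1/k}$. Bohr sets contain $0$, so the process stops at a list $a_1,\ldots,a_j$ with $j<k$. Write $B=B(a_1,\ldots,a_j)$, and choose $\gamma$ satisfying \eqref{helly} for this list (padded with zeros).

Let $a$ be significant and $B_a=B(a_1,\ldots,a_j,a)$, so that $|B|\le p^{1/k}|B_a|$. The $T+1$ translates $B_a+u\gamma$, $0\le u\le T$, lie in
\[
B'=\{y:\|a_iy/p\|\le2t\text{ for }1\le i\le j\}.
\]
Cutting $[-2t,2t]$ into four intervals of length $t$ covers $B'$ by $4^j$ translates of $B$. Hence $|B'|\le T|B_a|$, and two of the translates of $B_a$ meet. So $q\gamma\in B_a-B_a$ for some $1\le q\le T\ll p^{\eta/3}$, and then $\|qa\gamma/p\|\le2t\ll p^{2\eta/3}H^{-d}$.
\end{proof}

\section{Polynomials concentrated on a progression}

The next result is a relative of the lemmas of Green and Tao on strongly recurrent polynomials \cite[Lemmas 3.2 and 4.5]{GT}. We give a proof because we need the exponent of $\delta$ to be independent of $n$.

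\begin{proposition}\label{rigid}
Let $R\in\mF_p[x_1,\ldots,x_n]$ have degree at most $d$. Suppose $\res{R(x)}\le H^d$ for at least $\delta H^n$ points of $[H]^n$, where $0<\delta\le1$. Put $\Lambda=\delta^{-4^{d+1}}$, and assume $\Lambda\le c\min(H,p/H^d)$ for a sufficiently small $c=c(n,d)>0$. Then there are $m\in\mF_p^\times$ and an integer polynomial $G=\sum_{|\nu|\le d}G_\nu x^\nu$ with
\[
G\equiv mR\pmod p,\qquad|G_\nu|\ll\Lambda H^{d-|\nu|}.
\]
Here $|\nu|$ is the total degree, and the implied constant depends only on $n,d$.
\end{proposition}

We begin with the multilinear case.

\begin{lemma}\label{rigid-ml}
Let $\Phi:(\mZ^n)^j\to\mF_p^k$ be multilinear, $H\le p$, $Y>0$ and $0<\delta\le1$. Suppose $\res{\Phi(h)}\le Y$ for at least $\delta H^{nj}$ points of $[-H,H]^{nj}$. Put $\Lambda=\delta^{-3(2^j-1)}$, and assume $\Lambda\le c\min(H,p/Y)$ for a sufficiently small $c=c(n,j,k)>0$. Then there is an integer $1\le m\ll\Lambda$ with
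\[
\res{m\Phi(e_{i_1},\ldots,e_{i_j})}\ll\Lambda Y/H^j\qquad\text{for all }i_1,\ldots,i_j.
\]
The implied constants depend only on $n,j,k$.
\end{lemma}

\begin{proof}
First let $j=1$. Let $S$ be the given set of points and $K=\lceil5^n/\delta\rceil$. By assumption $K^2\le H$ and $6K^2Y<p$. For $v\in[0,K]^n$, the translates $S+tv$ with $0\le t\le K$ lie in $[-2H,2H]^n$, so two of them meet. We can therefore choose $1\le q\le K$ and $z\in\mZ^k$ with $z\equiv q\Phi(v)$ and $|z|\le2Y$. Put $\lambda(v)=z/q\in\mQ^k$.

Suppose $v,v',v+v'\in[0,K]^n$. Multiplying $\lambda(v)+\lambda(v')-\lambda(v+v')$ by the three denominators gives an integer vector which is divisible by $p$ and has size at most $6K^2Y$. So it vanishes, and $\lambda(v)=\sum v_i\lambda(e_i)$ on $[0,K]^n$.

Consider the subgroup of $\mQ^k/\mZ^k$ generated by the $\lambda(e_i)$. Each generator has order at most $K$, so every element is $\lambda(v)$ for some $v\in[0,K]^n$ and thus has order at most $K$. The exponent $m$ of a finite abelian group is the order of one of its elements, so $m\le K$. The integer vectors $z_i=m\lambda(e_i)$ satisfy $z_i\equiv m\Phi(e_i)$ and $|z_i|\le2KY$.

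Suppose $Z=|z_i|>0$. Some line in the direction $e_i$ contains $\gg\delta H$ points of $S$. Split this line into residue classes modulo $m$. On each class, one coordinate of $\Phi$ is the reduction of an integer progression with difference $\pm Z$ and diameter at most $2HZ/m$. This progression meets at most $2HZ/(mp)+2$ of the intervals $[up-Y,up+Y]$, $u\in\mZ$. Therefore
\[
\delta H\ll m\Big(\frac{2Y}Z+1\Big)\Big(\frac{2HZ}{mp}+2\Big)\ll\frac{KHY}p+\frac{K^2Y}Z.
\]
For small $c$ the first term on the right is absorbed by the left side. Hence $Z\ll\delta^{-3}Y/H$, as required.

Now let $j>1$. For $\gg\delta H^{n(j-1)}$ tuples $h'=(h_1,\ldots,h_{j-1})$, the inequality $\res{\Phi(h',h_j)}\le Y$ holds for $\gg\delta H^n$ values of $h_j$. Apply the linear case to each such $h'$. One multiplier $m_1\ll1/\delta$ occurs for $\gg\delta^2H^{n(j-1)}$ of them. At these points the multilinear map $h'\mapsto(m_1\Phi(h',e_i))_i$ has size $O(\delta^{-3}Y/H)$. The lemma follows by induction, since $2\cdot3(2^{j-1}-1)+3=3(2^j-1)$.
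\end{proof}

\begin{proof}[Proof of proposition \ref{rigid}]
Let $S\subset[H]^n$ be the given set, and put $\Lambda_j=\prod_{j<i\le d}\delta^{-3\cdot4^i}$, so that $\Lambda_0\le\Lambda$. For $j=d,\ldots,0$ we construct an integer $1\le m_j\ll\Lambda_j$ and an integer polynomial $G^{(j)}$ with coefficients $O(\Lambda_jH^{d-|\nu|})$, such that
\[
R_j=m_jR-G^{(j)}\in\mF_p[x_1,\ldots,x_n]
\]
has degree at most $j$. We start with $m_d=1$ and $G^{(d)}=0$.

At stage $j\ge1$ we have $\res{R_j(x)}\ll\Lambda_jH^d$ on $S$. By $j$ applications of Cauchy--Schwarz, there are $\gg\delta^{2^j}H^{nj}$ tuples $h\in[-H,H]^{nj}$ for which $S$ contains a cube $\{x+\sum\omega_ih_i:\omega\in\{0,1\}^j\}$. For these tuples,
\[
\res{\Delta_{h_1}\cdots\Delta_{h_j}R_j}\ll\Lambda_jH^d.
\]
The values of this multilinear form at basis vectors are the degree $j$ coefficients of $R_j$, multiplied by divisors of $j!$. By lemma \ref{rigid-ml} there is $1\le m\ll\delta^{-3\cdot4^j}$ such that the degree $j$ part of $j!\,mR_j$ lifts to an integer form $G'$ with coefficients $O(\Lambda_{j-1}H^{d-j})$. We put $m_{j-1}=j!\,mm_j$ and $G^{(j-1)}=j!\,mG^{(j)}+G'$.

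Finally, $R_0$ is a constant with $\res{R_0}\ll\Lambda H^d$, and we add its least lift to $G^{(0)}$. Since $m_0\ll\Lambda\le cp$, we have $m_0\ne0$ in $\mF_p$.
\end{proof}

\section{Proof for characters and for functions with small Fourier coefficients}

The only property of the summand that we use is a moment bound.

\begin{definition}
A function $w:\mF_p\to\mC$ with $|w|\le1$ has \emph{level} $\theta$, with constants $(C_s)_{s\ge3}$, if
\begin{equation}\label{level}
\|A_{\gamma,N}w\|_{2s}^{2s}\le C_s\,\frac{p^{2\theta+1/s}}N
\end{equation}
for all integers $s\ge3$, all $\gamma\in\mF_p^\times$ and all $p^{1/5}\le N\le p$.
\end{definition}

For characters this comes from Shao's mean value version of the Burgess bound.

\begin{theorem}[{\cite[Theorem 1.1]{Sha}}]\label{shao}
Let $\chi$ be a non-trivial character modulo $p$, and let $s\ge1$ and $p^{1/(2s)}\le N\le p$ be integers. If the integers $0\le y_1<\ldots<y_J<p$ satisfy $y_{j+1}-y_j\ge N$, then
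\[
\sum_{j=1}^J\max_{h\le N}\Big|\sum_{t=1}^h\chi(y_j+t)\Big|^{2s}\ll_{s,\epsilon}p^{1/2+1/(2s)+\epsilon}N^{2s-2}.
\]
\end{theorem}

\begin{lemma}\label{levels}
Non-trivial characters have level $\frac14$, with $C_s$ depending only on $s$. The functions in theorem \ref{main-pv} have level $\frac12$, with $C_s$ depending only on $s$ and $C$.
\end{lemma}

\begin{proof}
Since $A_{\gamma,N}\chi(y)=\chi(\gamma)A_{1,N}\chi(y/\gamma)$, we may take $\gamma=1$. Let $N'=\lceil N\rceil$ and $M(y)=\max_{h\le N'}|\sum_{t=1}^h\chi(y+t)|$. Applying theorem \ref{shao} to each residue class modulo $N'$ in $[0,p)$ gives $\|M\|_{2s}^{2s}\ll p^{1/2+1/s}N^{2s-1}$. By partial summation,
\[
|A_{1,N}\chi(y)|\ll\frac1N\sum_{j\in\mZ}\frac{M(y+jN')}{(1+|j|)^2},
\]
and Minkowski's inequality gives \eqref{level}.

For $w$ as in theorem \ref{main-pv}, the multiplier of $A_{\gamma,N}$ is supported on $O(p/N)$ frequencies. So Parseval gives $\|A_{\gamma,N}w\|_2^2\ll p/N$. This suffices because $|A_{\gamma,N}w|\ll1$.
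\end{proof}

\begin{theorem}\label{general}
Let $\frac14\le\theta\le\frac12$, $0<\kappa\le\frac1{20}$ and $H=\lceil p^{(\theta+\kappa)/d}\rceil$. If $w$ has level $\theta$ and $\rk_B(F)\ge\rho_0$, then $|(\mu,w)|\ll p^{-\delta}$ for some $\delta(d,\kappa)>0$. The implied constant may depend on the $C_s$.
\end{theorem}

\begin{proof}[Proof of theorems \ref{main} and \ref{main-pv} assuming theorem \ref{general}]
We may assume $\kappa\le\frac1{20}$. Take $\theta=\frac14$ or $\frac12$, as in lemma \ref{levels}. The sides of $\cB$ are at least $p^{\theta/d+\kappa}\gg Hp^{\kappa/2}$. So $\cB$ is tiled by translates of $[H]^n$, apart from a proportion $O(p^{-\kappa/2})$. Translation does not change $F_d$, so theorem \ref{general} applies to each tile.
\end{proof}

For the proof of theorem \ref{general} we fix
\[
X=H^d,\qquad r=800\,d4^d,\qquad\eta=\frac1{16r^2}.
\]
Then $7d2^d\eta^{-2}=1792\cdot800^4\,d^52^{9d}<\rho_0$. We call $F$ \emph{spread} if
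\[
\mu(\{y+\gamma t:|t|\le X\})\le p^{-2/r}\qquad\text{for all }y\in\mF_p,\ \gamma\in\mF_p^\times.
\]

\subsection{Proof for spread polynomials}
Apply proposition \ref{dilation}, lemma \ref{decomp} and \eqref{mobius}. Up to $O(p^{-1/2})$, they express $(\mu,w)$ as a signed sum of at most $p^{2\eta}$ terms $(\mu,g)$, where $g=A_{\gamma',N}w$ and $Xp^{-\eta}\le N\le X$. By \eqref{mult} we have $g=A_{\gamma',N/2}\,g$. H\"older's inequality then gives
\[
|g(y)|^{2r}\ll\frac1N\sum_t|\phi(2t/N)|\,|g(y+\gamma't)|^{2r}.
\]
Since $F$ is spread and $N\le X$, we have $\sum_t|\phi(2t/N)|\,\mu(z-\gamma't)\ll p^{-2/r}$ for every $z$. Using \eqref{level} with $s=r$, and $X\ge p^\theta$, we obtain
\[
|(\mu,g)|^{2r}\le(\mu,|g|^{2r})\ll\frac{p^{-2/r}}N\|g\|_{2r}^{2r}\ll\frac{p^{2\theta-1/r}}{N^2}\le p^{2\eta-1/r}\le p^{-1/(2r)}.
\]
Thus each term is $O(p^{-4\eta})$, and $|(\mu,w)|\ll p^{-2\eta}$.

\subsection{Proof for the remaining polynomials}
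If $F$ is not spread, we apply proposition \ref{rigid} to a suitable $R=(F-y_0)/\gamma_0$, with density $p^{-2/r}$. Here $\Lambda=p^{1/(100d)}\le H^{1/25}$ and $p/X\ge p^{2/5}$, so the hypotheses hold. We obtain
\[
F\equiv y_0+\gamma G\pmod p,\qquad G\in\mZ[x_1,\ldots,x_n],\qquad|G_\nu|\le H^{d-|\nu|+1/20},
\]
with $\gamma\ne0$ and $\deg G=d$. The reduction of $G$ modulo $p$ has Birch rank at least $\rho_0$. From now on $P_{q,N}$ refers to this $\gamma$. Put
\[
S(\alpha)=\mE_{x\in[H]^n}e(\alpha G(x)),
\]
so that $|\hat\mu(a)|=|S(a\gamma/p)|$. Let $Q=H^{1/10}$, choose the integer $J$ with $Q\le2^J<2Q$, and put $N_j=2^{j-J}X$ for $0\le j\le J$.

\begin{claim}\label{arcs}
\begin{enumerate}
\item If $|S(\alpha)|\ge1/p$, then $\|q\alpha\|\le1/(2N_0)$ for some $1\le q\le Q$.
\item If $q\le Q$, $(b,q)=1$ and $1/(4N_j)\le|q\alpha-b|\le1/N_j$, then $|S(\alpha)|\ll p^\epsilon N_j/X$.
\end{enumerate}
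\end{claim}

\begin{proof}
Let $1\le U\le H$, and apply lemma \ref{weyl} to $\alpha G$ with $L=U^{1/(d-1)}$. If $\Phi_G(h)=0$ for all $h$ counted there, then lemma \ref{zeros} modulo $p$ gives
\begin{equation}\label{alt1}
|S(\alpha)|\ll p^\epsilon U^{-200d},
\end{equation}
since $\rho_0\ge200d(d-1)2^{d-1}$. Otherwise a non-zero coordinate of some $\Phi_G(h)$ gives an integer $u$ with
\begin{equation}\label{alt2}
1\le u\ll H^{1/20}U,\qquad\|u\alpha\|\le U/X.
\end{equation}

For (1), take $U=H^{1/30}$. Then $U^{200d}\ge p^{5/3}$, so \eqref{alt1} fails. The integer $u\ll H^{1/12}$ in \eqref{alt2} has the required properties.

For (2), take $U=X/(8N_j)\le Q$. There is nothing to prove if $U<1$, and otherwise it suffices to exclude \eqref{alt2}. Suppose it holds, and write $\alpha=b/q+\beta$. Both $|u\beta|$ and $\|u\alpha\|$ are $O(H^{1/4-d})$, so $\|ub/q\|<1/Q$. Hence $q\mid u$, and
\[
\|u\alpha\|=|u\beta|\ge|q\alpha-b|\ge\frac1{4N_j}=\frac{2U}X,
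\]
a contradiction.
\end{proof}

Next we bound the major arc pieces of $\mu$ in $\ell^1$. Define
\[
W(q)=\mE_{k\bmod q}\big|\mE_{x\bmod q}\,c_q(k-G(x))\big|.
\]

\begin{claim}\label{l1}
For $q\le Q$ and $N\ge N_0$ we have $\|P_{q,N}\mu\|_1\ll W(q)+H^{-3/4}$.
\end{claim}

\begin{proof}
Let $T=qN$. The function $P_{q,N}\mu$ is the pushforward, under $k\mapsto y_0+\gamma k$, of the function on $\mZ$ given by
\[
v(k)=\mE_{x\in[H]^n}\,c_q(k-G(x))\,\frac1T\,\phi\Big(\frac{k-G(x)}T\Big).
\]
So it suffices to bound $\sum_k|v(k)|$. Tile $[H]^n$ by cubes of side $q$. The remaining points form a proportion $O(q/H)$. Since $|c_q|\le q$, they contribute $O(q^2/H)=O(H^{-4/5})$.

On each cube, $G$ varies by $O(qH^{d-1+1/20})$. Inside $\phi$, replace $G(x)$ by its value at a corner of the cube. In $\ell^1$ this costs
\[
\ll\frac{q^2H^{d-1+1/20}}T\le\frac{QH^{d-1+1/20}}{N_0}\ll H^{-3/4}.
\]
The average over a cube is now $\mE_{x\bmod q}\,c_q(k-G(x))$ times a translate of $T^{-1}\phi(k/T)$. The second factor has $\ell^1$ norm $O(1/q)$ on each residue class modulo $q$. So the product has $\ell^1$ norm $O(W(q))$.
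\end{proof}

\begin{claim}\label{euler}
For $\frac23\le\lambda\le1$ we have $\sum_{q\le Q}W(q)^\lambda\ll p^\epsilon$.
\end{claim}

\begin{proof}
By the Chinese remainder theorem, $W$ is multiplicative. For a prime power $\ell^k$ we have $c_{\ell^k}(t)=\ell^k1_{\ell^k\mid t}-\ell^{k-1}1_{\ell^{k-1}\mid t}$, so $W(\ell^k)\le2$.

Fibre dimension is upper semicontinuous in projective families. Hence the forms of degree $d$ with Birch rank less than $\rho_0$, together with the zero form, make up a closed subset of the space of coefficients over $\mZ$. It is cut out by finitely many integer polynomials depending only on $n$ and $d$. One of them is non-zero at $G_d$, because this is so modulo $p$. Multiplying its value by $d!$ gives an integer $0<|D|\le p^{O(1)}$ with the following property: every prime $\ell\nmid D$ exceeds $d$, and $G\bmod\ell$ has degree $d$ and Birch rank at least $\rho_0$.

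We show that $W(\ell^k)\ll\ell^{-3}$ for $\ell\nmid D$ and all $k\ge1$. For $k=1$, apply lemma \ref{weyl} to $bG/\ell$ on $[\ell]^n$, with $\ell\nmid b$ and $L=\ell/3$. The condition there forces $\Phi_G(h)\equiv0\pmod\ell$. So by lemma \ref{zeros},
\[
W(\ell)\le\sum_{b=1}^{\ell-1}|\mE_{x\bmod\ell}\,e(bG(x)/\ell)|\ll\ell^{2-\rho_0/2^{d-1}}\le\ell^{-3}.
\]
Now let $k\ge2$. If $\nabla G(x)\not\equiv0\pmod\ell$, then as $z$ varies, $G(x+\ell^{k-1}z)$ is uniformly distributed on a coset of $\ell^{k-1}\mZ/\ell^k\mZ$. The function $c_{\ell^k}$ has mean zero on every such coset. So $W(\ell^k)$ is at most twice the proportion of $x\in\mF_\ell^n$ with $\nabla G(x)=0$. The points at infinity of this variety satisfy $\nabla G_d=0$, so its dimension is at most $n-\rho_0$. Hence the proportion is $O(\ell^{-\rho_0})$.

It follows that
\[
\sum_{q\le Q}W(q)^\lambda\le Q^\epsilon\prod_\ell\Big(1+\sum_{k\ge1}\frac{W(\ell^k)^\lambda}{\ell^{k\epsilon}}\Big)
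\le Q^\epsilon\prod_{\ell\mid D}O_\epsilon(1)\prod_{\ell\nmid D}\big(1+O_\epsilon(\ell^{-2})\big).
\]
This is $\ll(Q|D|)^\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{general}]
Put $D_{q,j}=P_{q,N_j}-P_{q,N_{j+1}}$ for $j<J$, and $D_{q,J}=P_{q,N_J}$. Let $f_{q,j}=D_{q,j}\mu$. By claim \ref{arcs}(1), lemma \ref{decomp} and the symmetry of the operators,
\[
(\mu,w)=\sum_{q\le Q}\sum_{j=0}^J(f_{q,j},w)+O(p^{-1/2}).
\]
Fix $f=f_{q,j}$. By \eqref{mult}, $\hat f$ is supported on the $O(p/N_j)$ frequencies with $\|qa\gamma/p\|\le1/N_j$. On this set $|\hat f(a)|\ll p^\epsilon N_j/X$. For $j<J$ this is claim \ref{arcs}(2), since $\psi(N_jt)-\psi(2N_jt)$ vanishes for $|t|\le1/(4N_j)$. For $j=J$ it is trivial. Therefore
\[
\|f\|_2^2\ll p^{2\epsilon}N_j/X^2,\qquad f=A_{q\gamma,N_j/2}\,f.
\]
Put $g=A_{q\gamma,N_j/2}\,w$ and $s=\lceil1/\kappa\rceil$. We have $p^{1/5}\le N_j/2\le p$, so \eqref{level} applies to $g$. By H\"older's inequality,
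\[
|(f,w)|=|(f,g)|\le\|f\|_1^{1-\frac1s}\big(\|f\|_2^2\,\|g\|_{2s}^{2s}\big)^{\frac1{2s}}
\ll\|f\|_1^{1-\frac1s}\Big(\frac{p^{2\theta+1/s+2\epsilon}}{X^2}\Big)^{\frac1{2s}}.
\]
Since $X^2\ge p^{2\theta+2\kappa}$, the last factor is at most $p^{\epsilon-\kappa/(2s)}$. By claims \ref{l1} and \ref{euler},
\[
\sum_{q\le Q}\sum_{j=0}^J\|f_{q,j}\|_1^{1-\frac1s}\ll(\log p)\big(p^\epsilon+QH^{-1/2}\big)\ll p^{2\epsilon}.
\]
Taking $\epsilon$ small gives $|(\mu,w)|\ll p^{-\kappa/(3s)}$. Together with the spread case, this proves the theorem with $\delta=\min(2\eta,\kappa/(3s))$.
\end{proof}

\end{document}
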